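# Descent and isomorphism of algebraic varieties are undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm decides whether a smooth projective variety with field of moduli ℚ, and with models over all completions of ℚ, has a model over ℚ. We also prove that the isomorphism problem is undecidable for smooth projective varieties, for smooth affine varieties, and for finitely generated commutative rings. This answers a question of Totaro. Finally, we construct infinitely many pairwise non-isomorphic smooth projective ℚ-varieties that are isomorphic over every completion of ℚ, disproving a conjecture of Mazur. All three results come from an analogue of Higman's embedding theorem for automorphism groups of varieties.

## 1. Introduction

A variety over $\overline{\mathbb Q}$ has *field of moduli* ℚ if it is isomorphic to all its Galois conjugates. Does it then have a model over ℚ? How far do the completions of ℚ control its models? And can one tell at all whether two varieties are isomorphic?

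### Previous results

**Existence of models.** Dèbes and Emsalem [DE] left open the local–global principle for descent of varieties. Couveignes and Hallouin [CH] disproved it by constructing a curve with field of moduli ℚ, with models over all completions, and with no model over ℚ. Bragg and Lieblich [BL] later showed that every finite étale gerbe over a field is the gerbe of models of a curve. These results describe which obstructions occur when the automorphism group is finite. They do not say whether one can determine if a given variety is obstructed.

**Isomorphism.** Totaro asked in 2007 whether isomorphism of varieties is decidable; see [P1, P2]. Over $\overline{\mathbb Q}$ it is decidable for curves, for smooth projective varieties with big canonical or anticanonical bundle, and for K3 surfaces with finite automorphism group; see Yasuda [Y] and the references there. The closest negative results concern other questions. It is undecidable whether an automorphism moves a given point into a given subvariety (Poonen [P1]), and whether one variety embeds in another (Kanel-Belov and Chilikov [KC]).

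**Finiteness of models.** Mazur calls two ℚ-varieties *companions* if they are isomorphic over ℝ and over every $\mathbb Q_p$. He conjectured that a smooth projective variety has only finitely many companions up to isomorphism [Ma, Conjecture 1]. Lesieutre [Le] and Dinh and Oguiso [DO] found varieties with infinitely many real forms. Such forms differ over a completion, so they are not companions.

To my knowledge, both decision problems and Mazur's conjecture were open.

### New results

Varieties are geometrically integral, and "r.e." means recursively enumerable. A sequence of varieties or rings is *computable* if an algorithm, given $m$, outputs equations for the $m$-th term. As in [CH], a model over a completion means a model over a number field that embeds in that completion.

Fix any r.e. set $\mathcal M$ of positive integers, for example the halting set. Put $L=\mathbb Q(\sqrt{13},\sqrt{17})$.

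**Theorem A.** *There is a computable sequence $(V_m)_{m\ge1}$ of smooth projective varieties over $L$ such that:*

1. *every $V_{m,\overline{\mathbb Q}}$ has field of moduli ℚ and has a model over every completion of ℚ;*
2. *$V_{m,\overline{\mathbb Q}}$ has a model over ℚ if and only if $m\in\mathcal M$.*

If $\mathcal M$ is not recursive, the set of obstructed $V_m$ is not even r.e. So no system of algorithmically verifiable obstructions accounts for all failures of the local–global principle for descent.

**Theorem B.**

1. *There is a computable sequence $(V_m)_{m\ge0}$ of smooth projective ℚ-varieties with the following property. For $m\geq1$ and every field $k$ of characteristic zero, $V_{m,k}\cong V_{0,k}$ if and only if $m\in\mathcal M$.*
2. *There is a computable sequence $(R_m)_{m\ge0}$ of finitely generated commutative domains such that, for $m\geq1$, $R_m\cong R_0$ if and only if $m\in\mathcal M$. The same equivalence holds for the $k$-algebras $R_m\otimes k$, for every field $k$ of characteristic zero. These are coordinate rings of smooth affine varieties.*

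In each of Theorems A and B(1), the varieties are fibres of one smooth projective family. In particular, they lie in a fixed projective space and have a fixed Hilbert polynomial.

**Theorem C.** *There are infinitely many pairwise non-isomorphic smooth projective ℚ-varieties that are all isomorphic over each completion of ℚ.*

The source of these results is the following realization theorem.

**Theorem D.** *There is a K3 surface $S$ over ℚ, with a faithful action of the free group $F$ of rank two, having the following property. For every $n\ge1$ and every r.e. subgroup $H\subset F^n$, there are a smooth projective ℚ-variety $X$ and a surjection $f:X\to S^n$ such that every automorphism of $X_{\overline{\mathbb Q}}$ descends to $S^n$, and the image of $\operatorname{Aut}(X_{\overline{\mathbb Q}})$ is exactly $H$.*

The hypothesis on $H$ is necessary, because the automorphisms of a projective variety can be enumerated.

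### Method

Three involutions act on a surface of degree $(2,2,2)$ in $(\mathbb P^1)^3$. If the surface has two nodes, they act on the two exceptional conics. We show that these two actions can be prescribed independently (§3). In a product of such surfaces, blowing up the diagonal between two conics forces an automorphism to act identically on them (§4). We can therefore impose finite systems of equations on automorphisms. In §2 we show that these systems define every r.e. subgroup of $F^n$.

Prescribing an action on a rational curve and then blowing up is an idea of Lesieutre [Le]. Encoding word problems in fibre products is an idea of Mihailova [Mi].

Our algorithms contain finitely many fixed data, whose existence we prove but which we do not write down. The dimensions are large. We make no claim about birational equivalence, or about decidability of descent for curves.

## 2. Definable subgroups

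Let $G=\mathrm{PGL}_2(\mathbb Q)$. The involutions
$$a(z)=-z,\qquad b(z)=2-z,\qquad c(z)=\frac z{2z-1}$$
have fixed points $\{0,\infty\}$, $\{1,\infty\}$, $\{0,1\}$. They generate the reflection group of an ideal triangle,
$$W=\langle a\rangle*\langle b\rangle*\langle c\rangle\subset G .$$
Let $F\subset W$ be the subgroup of words of even length. It is free on $x=ab$ and $y=ac$.

Elements of $W$ are represented by matrices in $\mathrm{GL}_2(\mathbb Z)$ congruent to $1$ modulo $2$. So neither $z\mapsto1/z$ nor $j(z)=1-z$ lies in $W$. Conjugation by $j$ exchanges $a$ and $b$ and fixes $c$.

Call a homomorphism $\rho:W\to G$ *admissible* if $\rho(a),\rho(b),\rho(c)$ are represented by linearly independent traceless matrices.

Every $\rho$ with non-solvable image is admissible. Indeed, the three generators have nontrivial images, which are involutions and hence traceless. If they were dependent, a nonzero traceless matrix would anticommute with all three. The image would then preserve its set of one or two eigenlines, and would be solvable.

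**Definition.** A *system* is a finite set $E$ of *constraints*. Each constraint $e$ consists of two admissible homomorphisms $\rho_e,\rho'_e$ and two variables $v_e,v'_e$. Variables may occur repeatedly. A *solution* is a tuple $(w_e)\in W^E$ for which the assignments
$$v_e\mapsto\rho_e(w_e),\qquad v'_e\mapsto\rho'_e(w_e)\qquad(e\in E)$$
give each variable a single value. The solutions form a group $\mathrm{Sol}$. A subgroup of $G^n$ is *definable* if it is the set of values taken by some $n$-tuple of variables on the solutions of some system.

The group $W$ and the graph of any admissible homomorphism are definable. Anything built from definable subgroups by conjunction, identification of variables and existential quantification is definable. In particular, so are intersections and composites of definable relations.

**Lemma 2.1.** *The group $F$ is definable. So is the graph of every homomorphism $\alpha:F\to W$ with non-solvable image.*

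*Proof.* Define $\lambda(a)=j$, $\lambda(b)=aja$, $\lambda(c)=cajac$. The first two are distinct involutions fixing $\infty$. The third has fixed points $1/2$ and $1/4$, so it is not upper triangular. Hence $\lambda$ is admissible. All three lie in $jW$, so $\lambda^{-1}(W)=F$. Thus $F$ is definable.

Let $g,h$ be matrices representing $\alpha(x),\alpha(y)$. They have no common eigenvector, so the $2\times2$ matrix $M=gh-hg$ is invertible. The matrices $M,Mg,Mh$ are traceless. Sending $a,b,c$ to them defines an extension $W\to G$ of $\alpha$, because $M^2$ is scalar. This extension has non-solvable image, so it is admissible. Restrict its graph to $F$. ∎

For a normal subgroup $N\subset W$, let $\equiv_N$ denote the subgroup $\{(u,v):uN=vN\}$ of $W^2$.

**Lemma 2.2.** *Let $k_1,\dots,k_s\in[W,W]$. Let $N$ be the normal closure of all the commutators $[k_i,a]$, $[k_i,b]$, $[k_i,c]$. Then $\equiv_N$ is definable.*

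*Proof.* The involutions
$$t_1=b,\quad t_2=c,\quad t_3=aca,\quad t_4=aba$$
generate a subgroup $W'$ of index two in $W$, and $W'$ is their free product. Their fixed points are $\{\infty,1\}$, $\{1,0\}$, $\{0,-1\}$, $\{-1,\infty\}$. Hence conjugation by $\mu(z)=(z-1)/(z+1)$ permutes them cyclically. Since $\mu a\mu^{-1}$ is $z\mapsto1/z$, we have $W'=W\cap\mu^{-1}W\mu$. So $W'$ is definable.

Call a quadruple $(u_1,\dots,u_4)$ of involutions of $W$ *good* if the homomorphism $W'\to W$, $t_i\mapsto u_i$, has definable graph. Good quadruples are preserved by three operations.

* **Applying an automorphism of $W$ to all entries.** Automorphisms of $W$ are admissible.
* **Permuting the entries.** Conjugation by $\mu$ gives a 4-cycle. The automorphism $c\mapsto aca$ of $W$, fixing $a$ and $b$, restricts on $W'$ to the transposition of $t_2$ and $t_3$.
* **The move** $(u_1,u_2,u_3,u_4)\mapsto(u_2u_1u_2,\,u_2,\,u_3,\,u_3u_4u_3)$. This is precomposition with the restriction to $W'$ of the automorphism $b\mapsto cbc$ fixing $a$ and $c$.

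The admissible homomorphism $(a,b,c)\mapsto(j,b,c)$ sends $(t_1,\dots,t_4)$ to $(b,c,c,a)$. So $(a,b,c,u)$ is good for $u=c$, and by symmetry for $u=a$ and $u=b$.

Suppose $(a,b,c,u)$ is good. Apply the move, apply it again with positions 1 and 3 exchanged, and conjugate by $b$:
$$(a,b,c,u)\mapsto(bab,b,c,cuc)\mapsto(bab,b,bcb,babcucbab)\mapsto(a,b,c,abc\,u\,cba).$$
Thus we may conjugate $u$ by $abc$. By symmetry we may conjugate it by any of the six products of $a,b,c$ in some order.

These six words generate the kernel of the map $W\to(\mathbb Z/2)^2$ sending $a,b,c$ to the three nonzero elements: they are its Schreier generators for the transversal $\{1,a,b,c\}$. This kernel contains $[W,W]$.

So for $k\in[W,W]$ and $u\in\{a,b,c\}$, both $(a,b,c,u)$ and $(a,b,c,kuk^{-1})$ are good. The image of the resulting homomorphism $W'\to W^2$ is definable. It is generated by the diagonal and $(u,kuk^{-1})$. It is therefore congruence modulo the normal closure of $[k,u]$. Finally, the composite of $\equiv_{N_1}$ and $\equiv_{N_2}$ is $\equiv_{N_1N_2}$. ∎

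We now use three embedding theorems.

* Every finitely generated recursively presented group embeds in a finitely presented group (Higman [H]).
* There is a finitely presented acyclic group $\Pi$ containing every finitely presented group ([BDM]; see also [Br]).
* Every countable group embeds in a quotient of $W$. This holds for every nontrivial free product other than $\mathbb Z/2*\mathbb Z/2$ [LS, §V.10].

**Lemma 2.3.** *There is a normal subgroup $N\subset W$ such that $\equiv_N$ is definable and every finitely generated recursively presented group embeds in $W/N$.*

*Proof.* It suffices to embed $\Pi=\langle g_1,\dots,g_l\mid r_1,\dots,r_s\rangle$. Choose a quotient map $\pi$ of $W$ whose image contains $\Pi$. As $\Pi$ is perfect, $g_i=\pi(w_i)$ for some $w_i\in[W,W]$. Put $k_i=r_i(w_1,\dots,w_l)$ and take $N$ as in Lemma 2.2.

Then $\pi$ factors through $W/N$. The subgroup of $W/N$ generated by the $w_i$ maps onto $\Pi$. The kernel is normally generated by the $k_i$, which are central. Since $H_1(\Pi)=H_2(\Pi)=0$, this central extension splits. ∎

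**Corollary 2.4.** *Let $Q$ be finitely generated and recursively presented, and let $\alpha,\beta:F\to Q$ have non-solvable images. Then $\{(u,v)\in F^2:\alpha(u)=\beta(v)\}$ is definable.*

*Proof.* Embed $Q$ in $W/N$ and lift $\alpha,\beta$ to homomorphisms $F\to W$. Their graphs are definable by Lemma 2.1, and so is $\equiv_N$. ∎

**Theorem 2.5.** *Every r.e. subgroup $H\subset F^n$ is definable.*

*Proof.* We use the Higman–Neumann–Neumann words [LS, §IV.3]. Put $x'=yxy^{-1}$ and
$$u_i=y\,x'^{-i}x\,x'^{\,i}\,y^{-1}\cdot x^{-i}x'^{-1}x^i\qquad(i\ge1).$$
For any group $D$ and any elements $d_i\in D$, consider
$$Q(D,(d_i))=\langle D,F\mid u_i=d_i\ (i\geq1)\rangle .$$
This is the HNN extension of $D*\langle x,x'\rangle$ with stable letter $y$ and relations
$$yxy^{-1}=x',\qquad y(x'^{-i}xx'^{\,i})y^{-1}=d_i\,x^{-i}x'x^i .$$
Both families being conjugated are free bases of the subgroups they generate; for the second, project to $\langle x,x'\rangle$. So $D$ embeds in $Q(D,(d_i))$, and the image of $F$ is non-solvable.

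The subgroup $U=\langle u_1,u_2,\dots\rangle\subset F$ is definable. To see this, apply Corollary 2.4 to the two embeddings of $F$ in the amalgam $F*_UF$ and project to the first coordinate.

Let $(d_{i1},\dots,d_{in})_{i\ge1}$ be a computable enumeration of $H$. For $1\le k\le n$ let $Q_k=Q(D,(d_{ik})_i)$, where $D$ is a second copy of $F$. By Corollary 2.4, the relation
$$\mathcal R_k=\{(u,d)\in F\times D:u=d\text{ in }Q_k\}$$
is definable. If $u$ is a word in the $u_i$, the only $d$ with $(u,d)\in\mathcal R_k$ is the same word in the $d_{ik}$. Therefore
$$H=\{(d_1,\dots,d_n):\text{ there is }u\in U\text{ with }(u,d_k)\in\mathcal R_k\text{ for all }k\}.\qquad∎$$

## 3. K3 surfaces with two prescribed actions

**Proposition 3.1.** *Let $(\rho_e,\rho'_e)$ be a finite list of pairs of admissible homomorphisms, with repetitions allowed. There are K3 surfaces $S_e$ over ℚ, each with an action of $W$ over ℚ and two disjoint "marked" curves $C_e,C'_e$ identified with $\mathbb P^1_{\mathbb Q}$, such that:*

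1. *$W$ preserves $C_e$ and $C'_e$, and acts on them through $\rho_e$ and $\rho'_e$.*
2. *If a $\overline{\mathbb Q}$-isomorphism $S_e\to S_{e'}$ takes $C_e\cup C'_e$ to $C_{e'}\cup C'_{e'}$, then $e=e'$ and the isomorphism is an element of $W$.*
3. *The open set $S_e^\circ=S_e\setminus(C_e\cup C'_e)$ contains a Galois-stable set of $\overline{\mathbb Q}$-points, called minimal points, with two properties. If $P,P'$ are minimal and $wP=P'$ with $w\in W$, then $w=1$. Every number field is $\mathbb Q(P)$ for some minimal $P$.*

The surfaces will be chosen one after another, so the first does not depend on the rest of the list. We fix a pair $(\rho,\rho')$ and drop the index.

### Step 1. The family and the action

Let $A_1,A_2,A_3$ be traceless matrices representing $\rho(a),\rho(b),\rho(c)$. Put
$$q(z)=\det(z_1A_1+z_2A_2+z_3A_3)=\sum_{i\le j}q_{ij}z_iz_j .$$
This form is nondegenerate, and $q_{ii}\ne0$. Its conic parametrizes nilpotent matrices up to scalars. Taking kernels identifies the conic with $\mathbb P^1_{\mathbb Q}$.

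Define $q'$ in the same way from $\rho'$, and put $r=q'(z_2z_3,z_1z_3,z_1z_2)$. The quartic $r$ is absolutely irreducible, since $q'$ is and no $z_i$ divides $r$.

Let $\Psi$ be the seven-dimensional space of cubics spanned by $z_1z_2z_3$ and the $z_i^2z_j$ with $i\neq j$. For $\psi\in\Psi$ consider the surface of degree $(2,2,2)$
$$\bar S_\psi:\quad q+\psi+r=0\qquad\text{in }\mathbf P=(\mathbb P^1)^3 .$$
It has ordinary double points at $o=(0,0,0)$ and $o'=(\infty,\infty,\infty)$, with tangent cones $q$ and $q'$. The inversion $z_i\mapsto1/z_i$ preserves $\Psi$ and exchanges the roles of these two points.

Let $S_\psi$ be the blow-up at $o$ and $o'$, with exceptional conics $C$ and $C'$. When $S_\psi$ is smooth, it is a K3 surface by adjunction.

In that case let $s_i$ be the covering involution of the projection that forgets $z_i$. It is biregular, since $S_\psi$ is a K3 surface. Let $a,b,c$ act by $s_1,s_2,s_3$.

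Write the equation as $f_2z_1^2+f_1z_1+f_0$. Then $s_1$ is $z_1\mapsto-z_1-f_1/f_2$. It is regular at $o$ and fixes $o$, and its linear part is
$$z_1\mapsto-z_1-(q_{12}z_2+q_{13}z_3)/q_{11}.$$
This is the $q$-orthogonal reflection in the first basis vector, that is, $M\mapsto-A_1MA_1^{-1}$. So $s_1$ acts on $C$ as $\rho(a)$. The same calculation applies to $s_2$, $s_3$ and at $o'$. This gives (1).

### Step 2. The discriminant

Let $\mathbf P^\circ\subset\mathbf P$ consist of the points with at most one coordinate $0$ and at most one coordinate $\infty$. Its complement is the union of the six coordinate lines through $o$ or $o'$. Since $q_{ii},q'_{ii}\neq0$, the surface $\bar S_\psi$ meets these lines only at $o$ and $o'$.

Up to permuting coordinates, $\mathbf P^\circ$ is covered by the chart $\mathbb G_m\times\mathbb A^2$ with coordinates
$$t=z_1,\qquad u=z_1/z_2,\qquad v=z_3/z_1 .$$
After division by the nowhere vanishing section $z_1z_2^2$, the equation becomes
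$$t^{-1}q_0(u,v)+\psi_0(u,v)+t\,r_0(u,v)=0. \tag{3.1}$$
Here $\psi_0$ ranges over a space containing $1,u,v$.

The $t$-derivative of (3.1) vanishes exactly on $\Sigma=\{q=r\}\cap\mathbf P^\circ$, which does not depend on $\psi$. This surface is irreducible: $q-r$ has irreducible top-degree part, and it does not vanish identically on any divisor $z_i=0$ or $z_i=\infty$. Being singular at a given point of $\Sigma$ imposes three independent affine-linear conditions on $\psi$. So the discriminant
$$\mathcal D=\{\psi:S_\psi\text{ is singular}\}$$
has dimension at most $6$.

Let $\Sigma_0\subset\Sigma$ be the dense open set where all $z_i\in\mathbb G_m$ and $q\ne0$. Points of $\Sigma\setminus\Sigma_0$ contribute a subset of dimension at most $5$ to $\mathcal D$.

Along $\Sigma_0$ the second $t$-derivative of (3.1) is nonzero, so $\Sigma_0$ is smooth. By the Morse lemma with parameters, $S_\psi$ is singular, or has a node, at a point of $\Sigma_0$ exactly when the same is true of the curve $\{2q+\psi=0\}\subset\Sigma_0$.

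The linear system spanned by $q$ and $\Psi$ embeds $\Sigma_0$ in $\mathbb P^7$, because its ratios include $u$, $v$ and $t^{-1}q_0(u,v)$. The curves $2q+\psi=0$ form an affine chart of the space of hyperplane sections. The dual variety of $\Sigma_0$ is irreducible. If it is a hypersurface, a general point of it is a section with exactly one singular point, a node [V, Ch. 2]. We conclude:

> $\mathcal D$ has at most one component of codimension one. At a general point of such a component, the only singularity of $S_\psi$ is one node.

### Step 3. The Picard group

Let $h_i$ be the pullback of $\mathcal O(1)$ by the $i$-th projection. Let $I\subset H^2(S_\psi,\mathbb Q)$ be the span of $h_1,h_2,h_3,C,C'$. We have
$$h_i^2=0,\quad h_i\cdot h_j=2\ (i\neq j),\quad h_i\cdot C=h_i\cdot C'=C\cdot C'=0,\quad C^2=C'^2=-2 .$$
So $I$ is nondegenerate of dimension $5$.

The total space $\mathcal S\to\Psi$ of the family is smooth. The complement in $\mathcal S$ of $(C\cup C')\times\Psi$ is an affine-space bundle over $\mathbf P^\circ$, and $H^2(\mathbf P^\circ)=H^2(\mathbf P)$. By the Gysin sequence, the image of $H^2(\mathcal S,\mathbb Q)$ in $H^2(S_\psi,\mathbb Q)$ is $I$. By Deligne's global invariant cycle theorem [D, 4.1.1], every class invariant under $\pi_1(\Psi\setminus\mathcal D)$ comes from a smooth compactification of $\mathcal S$. So the space of invariants is exactly $I$.

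The group $\pi_1(\Psi\setminus\mathcal D)$ is generated by meridians. By Step 2 and the Picard–Lefschetz formula [V, Ch. 3], the monodromy group is generated by reflections in vanishing cycles that form one orbit up to sign. These cycles span $I^\perp$, since their orthogonal complement is the space of invariants.

A nonzero stable subspace of $I^\perp$ is not orthogonal to all vanishing cycles. It therefore contains one of them, and hence all of them. Thus $I^\perp$ is irreducible. The same argument applies to $I^\perp\otimes\mathbb Q_\ell$.

We now specialize, following Terasoma [T]. Hilbert's irreducibility theorem for $\ell$-adic representations [S, §10.6] says that, for $\psi\in\Psi(\mathbb Q)$ outside a thin set, $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ has the same image on $H^2(S_{\psi,\overline{\mathbb Q}},\mathbb Q_\ell(1))$ as the arithmetic fundamental group of $\Psi\setminus\mathcal D$.

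For such $\psi$, the span of the divisor classes is stable under monodromy. It contains $I$ and has dimension at most $20$, whereas $b_2=22$. Hence
$$\operatorname{Pic}(S_{\psi,\overline{\mathbb Q}})\otimes\mathbb Q=I .$$
These $\psi$ are Zariski dense in $\Psi$, and from now on we use only them.

The orthogonal complement $\Lambda$ of $C,C'$ in the Picard group is exactly $\bigoplus\mathbb Zh_i$. Otherwise, since $\bigoplus\mathbb Zh_i$ has discriminant $16$, the lattice $\Lambda$ would contain half of a sum of one, two or three distinct $h_i$. The last two cases have squares $1$ and $3$, which is impossible in an even lattice.

For the first case, all cohomology of $\mathcal O_{\mathbf P}(-1,-2,-2)$ vanishes, so $h^0(h_i)=2$. If $h_i=2D$, Riemann–Roch would give $h^0(D)\ge2$, and then $h^0(h_i)\ge3$.

### Step 4. Isomorphisms

Consider first an isomorphism between two of our surfaces that preserves the union of the marked curves and the set $\{h_1,h_2,h_3\}$. Since $h^0(h_i)=2$, it comes from an automorphism of $\mathbf P$ preserving $\{o,o'\}$. Such an automorphism has the form
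$$z_i\mapsto\tau_i\,z_{\pi(i)}^{\pm1},$$
with a common sign. It must carry one polynomial $q+r$ to a multiple $\lambda$ of the other, and one cubic to the same multiple of the other.

The first condition leaves finitely many automorphisms. Indeed, for fixed $\pi$ and sign, the coefficients of the $z_i^2$ determine the $\tau_i^2/\lambda$ (after composing with the inversion if necessary). The coefficient of $z_1^2z_2^2$ then determines $\lambda$.

Each of these finitely many automorphisms relates the two cubics by an invertible linear map of $\Psi$. For a map from a surface to itself, suppose this linear map is the identity. Then the automorphism fixes all the ratios $z_i/z_j$, so it is $z\mapsto\tau z$. In that case $\lambda=\tau^2$ and the linear map is multiplication by $\tau$, so $\tau=1$.

We can therefore choose the $\psi_e$ successively, outside proper closed subsets, so that:

> (∗) The only isomorphisms among the $S_e$ that preserve the union of the marked curves and the set $\{h_1,h_2,h_3\}$ are the identity maps.

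Let $\{i,j,k\}=\{1,2,3\}$. The isometry $s_i^*$ of $\Lambda$ fixes $h_j$ and $h_k$, and it is not the identity by (∗). So it is the reflection in $\alpha_i=h_j+h_k-h_i$, and
$$s_i^*h_i=2h_j+2h_k-h_i . \tag{3.2}$$

Now let $g$ be any isomorphism as in (2). Write $h=h_1+h_2+h_3$ on either surface. Precompose $g$ with an element of $W$ so that the nonnegative integer $h\cdot g^*h$ is minimal. Write $g^*h=\sum n_ih_i$ with $n_i\in\mathbb Z$.

Since $s_i^*h=h+2\alpha_i$, minimality gives $4n_i=\alpha_i\cdot g^*h\ge0$. From $h^2=12$ we get
$$n_1n_2+n_1n_3+n_2n_3=3 .$$
So $(n_i)$ is $(1,1,1)$ or a permutation of $(3,1,0)$. The latter is impossible: $h\cdot\Lambda\subset4\mathbb Z$, whereas $(3h_1+h_2)\cdot h_1=2$. Hence $g^*h=h$.

A class $\sum m_ih_i$ with square $0$ and $h$-degree $4$ satisfies $\sum m_i=\sum m_i^2=1$, so it is one of the $h_i$. Thus $g$ preserves $\{h_1,h_2,h_3\}$, and (∗) proves (2).

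### Step 5. Minimal points

This is the usual height argument for $(2,2,2)$ surfaces; compare [Wa]. Let $\eta_i(P)$ be the absolute logarithmic height of the $i$-th coordinate of $P$. The involution $s_i$ does not change $\eta_j$ or $\eta_k$. By (3.2), there is $\kappa>0$ with
$$\eta_i(s_iP)\ge2\eta_j(P)+2\eta_k(P)-\eta_i(P)-\kappa\qquad\text{for all }P\in S_\psi(\overline{\mathbb Q}).$$

Say that $i$ is *ascending* at $P$ if $\eta_j+\eta_k-\eta_i>\kappa$ there. Call $P$ *minimal* if all three indices are ascending. This condition is Galois-stable. It implies that all $\eta_i(P)>\kappa$, so $P\notin C\cup C'$.

Suppose that all three heights exceed $\kappa$ at $P$ and that $i$ is ascending. Then
$$\eta_i(s_iP)>\eta_j(P)+\eta_k(P)>\eta_i(P).$$
It follows that $j$ and $k$ are ascending at $s_iP$. By induction, every nonempty reduced word strictly increases $\eta_1+\eta_2+\eta_3$ at a minimal point. If $wP=P'$ with both points minimal, applying this to $w$ and $w^{-1}$ gives $w=1$.

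It remains to produce minimal points. For $[v]$ on the conic $q=0$, the point
$$P(v)=-\frac{\psi(v)}{r(v)}\,v$$
lies on $\bar S_\psi$. At a zero of $r$ on the conic, no $v_i$ vanishes: otherwise $[v]$ would be a coordinate point, and these are not on the conic. We may also require, when choosing $\psi$, that $\psi$ does not vanish at these finitely many zeros.

Each coordinate of $P(v)$ is then a function of degree $8$ on the conic $\cong\mathbb P^1_{\mathbb Q}$. So $\eta_i(P(v))=8\,\mathrm{ht}([v])+O(1)$, with the height taken on $\mathbb P^1$. When this height is large, $P(v)$ is minimal and has the same field of definition as $[v]$. Every number field has primitive elements of arbitrarily large height. This proves (3), which also shows that the action of $W$ is faithful. ∎

## 4. From systems to varieties

**Lemma 4.1.** *Let $Y$ be a product of K3 surfaces over $\overline{\mathbb Q}$. Every birational self-map $g$ of $Y$ is an automorphism, given by a permutation of the factors and isomorphisms between them.*

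*Proof.* The space $H^0(Y,\Omega^2)$ has a basis $(\omega_i)$ pulled back from the factors. The forms $\omega$ with $\omega\wedge\omega=0$ are the multiples of single $\omega_i$. So $g^*$ permutes the lines spanned by the $\omega_i$.

The kernel of $\omega_i$ is the tangent bundle to the fibres of the $i$-th projection. Hence each coordinate of $g$ depends on only one factor, and $g$ is a product of rational maps between factors. These maps are birational, and birational maps of K3 surfaces are isomorphisms. ∎

Let $S$ be the first surface supplied by Proposition 3.1, for the pair $(\mathrm{id},\mathrm{id})$. Permutations act on tuples by $(\gamma h)_i=h_{\gamma^{-1}(i)}$. The next statement contains Theorem D as the case $\Gamma=1$.

**Theorem 4.2.** *Let $\Gamma$ be a group of permutations of $\{1,\dots,n\}$, and let $H\subset F^n$ be a $\Gamma$-stable r.e. subgroup. There are a smooth projective ℚ-variety $X$ and a surjection $f:X\to S^n$ with the following properties, where $A=\operatorname{Aut}(X_{\overline{\mathbb Q}})$.*

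1. *Every element of $A$ is defined over ℚ and descends to $S^n$. We have $A=\tilde H\rtimes\Gamma$. The action on $S^n$ is given by a surjection $\tilde H\to H$ and the permutation action of $\Gamma$.*
2. *For every subgroup $\Delta\subset\Gamma$, every cocycle $\Delta\to H$ lifts to a cocycle $\Delta\to\tilde H$, and $H^1(\Delta,\tilde H)\to H^1(\Delta,H)$ is bijective.*
3. *Let $J\subset\{1,\dots,n\}$ be nonempty and $\Gamma$-stable. For $p\in(S^\circ)^J$, let $V(p)$ be the blow-up of $X$ along the fibre of $X\to S^J$ over $p$. These varieties form a smooth projective family over $(S^\circ)^J$, defined over ℚ, and*
$$\operatorname{Isom}_{\overline{\mathbb Q}}(V(p),V(p'))=\{g\in A:gp=p'\}.$$

*Proof.* **Construction.** By Theorem 2.5, choose a system defining $H$ through variables $v_1,\dots,v_n$. For each $i$, add a constraint $e_i$ with both variables equal to $v_i$ and both homomorphisms equal to the identity. Then add two more copies of every constraint. This does not change the subgroup defined.

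Call the resulting system $E$. We have $|E|\geq3$ and a surjection
$$\nu:\mathrm{Sol}\to H,\qquad(w_e)\mapsto(w_{e_1},\dots,w_{e_n}).$$
Apply Proposition 3.1 to the list consisting of $(\mathrm{id},\mathrm{id})$ followed by the pairs of $E$. Put
$$Y=S^n\times\prod_{\gamma\in\Gamma}\prod_{e\in E}S_e .$$
Call the first $n$ factors *outputs*, and index the others by pairs $(e,\gamma)$. Label $C_e$ by $v_e$ and $C'_e$ by $v'_e$.

Given marked curves on two different factors, their *link* is the diagonal of their product $\mathbb P^1\times\mathbb P^1$, multiplied by all the remaining factors. Let $Z\subset Y$ be the reduced union of the following subvarieties, for all $\gamma\in\Gamma$:

* the links between equally labelled curves on different factors $(e,\gamma)$ and $(e',\gamma)$;
* for each $i$, the links between the curve $C_{e_i}$ on the factor $(e_i,\gamma)$ and each of the two marked curves on output $\gamma(i)$;
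* the subvariety $T_\gamma$ where, for every $e\in E$, the coordinate $(e,\gamma)$ lies on $C_e$.

All of these have codimension at least $3$, and none contains another. So they are the irreducible components of $Z$. The group $\Gamma$ preserves $Z$ when $\delta\in\Gamma$ sends output $i$ to output $\delta(i)$ and the factor $(e,\gamma)$ to $(e,\delta\gamma)$.

**Automorphisms of $(Y,Z)$.** Let $g$ be a $\overline{\mathbb Q}$-automorphism of $Y$ preserving $Z$. By Lemma 4.1 it permutes the factors.

The projection of a component of $Z$ to a factor is either a marked curve or the whole factor. Every marked curve occurs, because the constraints were repeated. So $g$ respects the marked curves. By Proposition 3.1(2), it sends outputs to outputs, preserves each index $e$, and acts between corresponding factors by elements of $W$.

The $T_\gamma$ are the only components that restrict at least three coordinates, so $g$ permutes them. Hence $g$ sends $(e,\gamma)$ to $(e,\pi(\gamma))$, for a permutation $\pi$ independent of $e$. Let $\delta$ be its permutation of the outputs. The second kind of link gives $\delta(\gamma(i))=\pi(\gamma)(i)$ for all $\gamma$ and $i$. Thus $\delta=\pi(1)\in\Gamma$ and $\pi(\gamma)=\delta\gamma$.

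After composing with an element of $\Gamma$, we may therefore assume that $g$ is a tuple $(h,(\sigma_\gamma)_\gamma)$, with $h\in W^n$ and $\sigma_\gamma\in W^E$. Such a tuple preserves $Z$ exactly when it acts identically on any two linked curves. Within one copy of the system, all curves with the same label are joined by chains of links. So the condition is that $\sigma_\gamma\in\mathrm{Sol}$ and $\nu(\sigma_\gamma)=\gamma^{-1}h$ for every $\gamma$. We obtain
$$\operatorname{Aut}(Y,Z)=\tilde H\rtimes\Gamma,\qquad\tilde H=\{(h,\sigma)\in H\times\mathrm{Sol}^\Gamma:\nu(\sigma_\gamma)=\gamma^{-1}h\text{ for all }\gamma\}.$$
All these automorphisms are defined over ℚ, and $\tilde H\to H$ is surjective.

**Proof of (1).** Let $X\to Y$ be the functorial principalization of the ideal of $Z$ [K, Theorem 3.35]. It is a sequence of blow-ups in smooth centres that is an isomorphism over $Y\setminus Z$ and makes the ideal invertible. It commutes with smooth morphisms, in particular with automorphisms. So $\operatorname{Aut}(Y,Z)$ lifts to $X$.

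Since $Z$ has codimension at least two, its ideal is not invertible at any of its points. Hence $Z$ is exactly the locus over which $X\to Y$ is not an isomorphism. An automorphism of $X_{\overline{\mathbb Q}}$ induces an automorphism of $Y$ by Lemma 4.1, and this must preserve $Z$. So $A=\operatorname{Aut}(Y,Z)$. Take for $f$ the projection to the outputs.

**Proof of (2).** For any group $D$, let $\Delta$ act on $D^\Gamma$ by translating indices. The action on indices is free. Therefore $H^1(\Delta,D^\Gamma)$ is trivial (Shapiro's lemma), and invariant elements lift to invariant elements under $\nu:\mathrm{Sol}^\Gamma\to H^\Gamma$.

The map $h\mapsto\hat h=(\gamma^{-1}h)_\gamma$ from $H$ to $H^\Gamma$ is equivariant, and $\tilde H=H\times_{H^\Gamma}\mathrm{Sol}^\Gamma$.

Let $z$ be a cocycle in $H$. Write $\hat z_\delta=\nu(u)\,\delta(\nu(u))^{-1}$ with $u\in\mathrm{Sol}^\Gamma$. Then $\delta\mapsto(z_\delta,\,u\,\delta(u)^{-1})$ is a cocycle lifting $z$, and every lift has this form.

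Suppose $u$ and $u'$ give two lifts of $z$. Then $\nu(u')^{-1}\nu(u)$ is invariant. After multiplying $u'$ on the right by an invariant element, we may assume $\nu(u')=\nu(u)$. The element $(1,u'u^{-1})\in\tilde H$ then makes the two lifts cohomologous. Since $\tilde H\to H$ is surjective, (2) follows.

**Proof of (3).** Over $(S^\circ)^J$, the set $Z$ is pulled back from the product of the other factors. By functoriality, $X$ is there the product of $(S^\circ)^J$ with a smooth variety. Blowing up $X\times(S^\circ)^J$ along the graph of $X\to S^J$ therefore gives the required smooth family.

Let $Y_p$ be the fibre of $Y\to S^J$. The map $V(p)\to Y$ fails to be an isomorphism exactly over $Z\cup Y_p$. The fibre $Y_p$ is not contained in $Z$, since each component of $Z$ restricts a non-output coordinate. It contains no component of $Z$, and it is the only component of $Z\cup Y_p$ that projects to a point in some factor. Hence
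$$\{g\in\operatorname{Aut}Y_{\overline{\mathbb Q}}:g(Z\cup Y_p)=Z\cup Y_{p'}\}=\{g\in A:gp=p'\}. \tag{4.1}$$
By Lemma 4.1, every isomorphism $V(p)\to V(p')$ comes from an element of the left side. Conversely, every element of the right side lifts to the blow-ups. ∎

Fix an embedding of the family in $\mathbb P^N\times(S^\circ)^J$. Equations for $V(p)$ can then be computed from $p$ by substitution. The action of $W$ on points is also computable, since it is generated by three fixed morphisms.

## 5. The isomorphism problem

For $m\ge1$ put $x_m=y^mxy^{-m}\in F$. These elements freely generate a subgroup $F_\infty$.

### Proof of Theorem B(1)

Apply Theorem 4.2 with $n=1$, $\Gamma=1$ and
$$H=\langle x_m:m\in\mathcal M\rangle .$$
Choose a minimal point $p_0\in S^\circ(\mathbb Q)$. Put $p_m=x_mp_0$ and $V_m=V(p_m)$. This is a computable sequence.

The stabilizer of $p_0$ in $W$ is trivial. So $V_m\cong V_0$ over $\overline{\mathbb Q}$ exactly when $x_m\in H$, that is, when $m\in\mathcal M$. In that case the isomorphism is defined over ℚ. An isomorphism over any field of characteristic zero specializes to one over $\overline{\mathbb Q}$. ∎

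To pass to rings, we combine Jouanolou's affine torsor with Danielewski's fibre product trick.

**Lemma 5.1.** *Let $\mathcal X$ be an integral projective scheme over a noetherian ring $O$. There is an affine scheme $\mathcal J$ with a morphism $\mathcal J\to\mathcal X$, which is a composite of torsors under vector bundles, such that every $O$-automorphism of $\mathcal X$ lifts to an automorphism of $\mathcal J$.*

*Proof.* By [J], there is a torsor $J_0\to\mathcal X$ under a vector bundle $E_0$ with $J_0$ affine. We suppress pullbacks from the notation. Choose a vector bundle $P_0$ on $J_0$ with $E_0\oplus P_0\cong\mathcal O^s$, and put
$$\mathcal J=\operatorname{Tot}_{J_0}(P_0\oplus\mathcal O^{2s}).$$
Let $g$ be an automorphism, and let $J_1,E_1,P_1$ be the pullbacks of these data by $g$. We must show that $\mathcal J\cong g^*\mathcal J$ over $\mathcal X$.

Put $T=J_0\times_{\mathcal X}J_1$. Since $J_0$ is affine, the torsor $T\to J_0$ is trivial, so $T\cong\operatorname{Tot}_{J_0}(E_1)$. Let $P'$ be the restriction of $P_1$ to the zero section. Then $E_1\oplus P'\cong\mathcal O^s$ on $J_0$. On $T$ we have
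$$P_1\oplus\mathcal O^s\cong P_1\oplus E_1\oplus P'\cong P'\oplus\mathcal O^s .$$
Consequently, over $\mathcal X$,
$$\operatorname{Tot}_T(P_0\oplus P_1\oplus\mathcal O^s)\cong\operatorname{Tot}_{J_0}(E_1\oplus P_0\oplus P'\oplus\mathcal O^s)\cong\mathcal J .$$
The left side is symmetric in the indices $0$ and $1$. So it is also isomorphic to $g^*\mathcal J$. ∎

### Proof of Theorem B(2)

Keep $X$ and the points $p_m$ from the proof of (1). Let $O$ be obtained from ℤ by inverting a suitable positive integer. Then each K3 factor has a flat projective model over $O$ on which its three involutions act. So $A$ acts on the product of these models.

Blow up successively the closures of the centres of $X\to Y$. These are $A$-stable by functoriality. We obtain an integral projective model $\mathcal X$ of $X$ with an action of $A$, and an equivariant morphism to the model of $S$. Each $p_m$ extends to an $O$-point of that model.

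Take $\mathcal J=\operatorname{Spec}B$ from Lemma 5.1, of relative dimension $d$ over $\mathcal X$. Let $I_m\subset B$ be the ideal of the fibre over the $O$-point $p_m$. Define the extended Rees algebra
$$R_m=B[t,\,I_mt^{-1}]\subset B[t,t^{-1}].$$
This is a finitely generated domain. Generators of $I_m$ are computable from $p_m$. A presentation of $R_m$ is then computable by elimination, using Gröbner bases over ℤ.

If $m\in\mathcal M$, some element of $A$ sends $p_0$ to $p_m$. A lift of it to $\mathcal J$ identifies $I_0$ with $I_m$. So $R_m\cong R_0$.

For the converse, put $D_m=\operatorname{Spec}(R_m\otimes\overline{\mathbb Q})$. By specialization, it suffices to show that an isomorphism $\varphi:D_0\to D_m$ forces $m\in\mathcal M$.

Over $\overline{\mathbb Q}$, the ideal $I_m$ defines a smooth subvariety of codimension two in the smooth variety $\mathcal J_{\overline{\mathbb Q}}$. If $f_1,f_2$ are local equations for it, then $D_m$ is given locally by
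$$tu_1=f_1,\qquad tu_2=f_2 .$$
So $D_m$ is smooth. Its fibres over $\mathcal J_{\overline{\mathbb Q}}$ have dimension $2$ along this subvariety and dimension $1$ elsewhere.

By Zariski's main theorem, the fibres of $X\to Y$ have positive dimension exactly over $Z$. Therefore the fibres of the surjection $\pi_m:D_m\to Y$ have dimension greater than $d+1$ exactly over $Z\cup Y_{p_m}$.

Each $D_m$ is birational to $Y\times\mathbb A^{d+1}$ over $Y$. The variety $Y$ is not uniruled, so $\pi_m\varphi$ is constant on the general fibre of $\pi_0$. The same holds for $\varphi^{-1}$. Thus $\pi_m\varphi=g\pi_0$ for a birational self-map $g$ of $Y$, which is an automorphism by Lemma 4.1.

Comparing fibre dimensions gives $g(Z\cup Y_{p_0})=Z\cup Y_{p_m}$. By (4.1), $g\in A$ and $gp_0=p_m$. Hence $m\in\mathcal M$. ∎

## 6. Infinitely many companions

From now on $\Gamma=\mathrm{Gal}(L/\mathbb Q)\cong(\mathbb Z/2)^2$. Let $\Delta_1,\Delta_2,\Delta_3$ be its subgroups of order two, with fixed fields $L_1,L_2,L_3$.

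Every completion of ℚ contains one of the $L_i$. Indeed, $17$ is a square in ℝ, $\mathbb Q_2$ and $\mathbb Q_{13}$, and $13$ is a square in $\mathbb Q_{17}$. At any other prime, one of $13$, $17$, $13\cdot17$ is a square.

We shall use the following embedding twice. Let $\Phi$ be a free group of finite rank with an action of $\Gamma$, and choose an embedding $\epsilon:\Phi\to F$. Then
$$\Phi\to F^\Gamma,\qquad u\mapsto(\epsilon(\gamma^{-1}u))_\gamma \tag{6.1}$$
is a computable $\Gamma$-equivariant embedding.

### Proof of Theorem C

Let $\Phi$ be the free group on the six-element $\Gamma$-set
$$\Omega=\Gamma/\Delta_1\sqcup\Gamma/\Delta_2\sqcup\Gamma/\Delta_3 .$$
Each $\Delta_i$ fixes some letter $t_i$. No letter is fixed by all of $\Gamma$, so only the identity of $\Phi$ is fixed by $\Gamma$.

Let $H$ be the kernel of the map $\Phi\to\mathbb Z$ sending each letter to $1$. By (6.1), it is a $\Gamma$-stable r.e. subgroup of $F^\Gamma$. Fix a letter $t$. For $m\in\mathbb Z$ define a cocycle with values in $H$ by
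$$z^m_\delta=t^m\,\delta(t)^{-m}.$$

These cocycles have distinct classes in $H^1(\Gamma,H)$. Suppose that $z^{m'}_\delta=h\,z^m_\delta\,\delta(h)^{-1}$ for all $\delta$, with $h\in H$. Then $t^{-m'}ht^m$ is fixed by $\Gamma$, so it is trivial. Its exponent sum is $m-m'$, so $m=m'$.

Each $z^m$ is a coboundary on each $\Delta_i$. Indeed, $h=t^mt_i^{-m}$ lies in $H$, and $z^m_\delta=h\,\delta(h)^{-1}$ for $\delta\in\Delta_i$.

Take $X$ from Theorem 4.2. Lift $z^m$ to a cocycle $\tilde z^m$ in $\tilde H$, and define a homomorphism
$$\phi_m:\Gamma\to A,\qquad\phi_m(\delta)=\tilde z^m_\delta\,\delta .$$
By Theorem 4.2(2), the restrictions of the $\phi_m$ to any one $\Delta_i$ are all conjugate.

Suppose $g\in A$ conjugates $\phi_m$ to $\phi_{m'}$, and let $\gamma$ be its image in $\Gamma$. Since $\Gamma$ is abelian, $g\phi_m(\gamma)^{-1}\in\tilde H$ also conjugates $\phi_m$ to $\phi_{m'}$. So $z^m$ and $z^{m'}$ are cohomologous, and $m=m'$.

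Let $X_m$ be the twist of $X$ by the composite of $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)\to\Gamma$ with $\phi_m$. It is a smooth projective ℚ-variety. The Galois group acts trivially on $A$. So two such twists are isomorphic over a number field $k$ exactly when the two homomorphisms, restricted to $\mathrm{Gal}(\overline{\mathbb Q}/k)$, are conjugate in $A$.

The $X_m$ are therefore pairwise non-isomorphic over ℚ. They are isomorphic over each $L_i$, and hence over each completion of ℚ. ∎

## 7. Descent to the field of moduli

We now prove Theorem A.

### The group

Put $\Delta_0=\Gamma$. In the free product $\Gamma*\langle t\rangle$, with $t$ of infinite order, put
$$\Delta_{m,i}=t^{4m+i}\,\Delta_i\,t^{-(4m+i)}\qquad(m\ge0,\ 0\le i\le3).$$
Let $R$ be the subgroup generated by

* $\Delta_{0,0}=\Gamma$;
* the $\Delta_{m,i}$ with $m\ge1$ and $i=1,2,3$;
* the $\Delta_{m,0}$ with $m\in\mathcal M$.

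The conjugates $t^k\Gamma t^{-k}$ generate their free product. So $R$ is the free product of the listed subgroups. Write $g\mapsto\bar g$ for the retraction onto $\Gamma$ that kills $t$.

We define two homomorphisms $R\to F^\Gamma\rtimes\Gamma$. Both are the identity on $\Gamma$ and commute with the projections to $\Gamma$.

First, $\Gamma*\langle t\rangle=\Phi\rtimes\Gamma$, where $\Phi$ is free on the four elements $\gamma t\gamma^{-1}$. So (6.1) gives an injective homomorphism $\iota:R\to F^\Gamma\rtimes\Gamma$.

Second, put $\beta_0=1$ and $\beta_m=(x_m,1,1,1)\in F_\infty^\Gamma$ for $m\geq1$. Define $\theta:R\to F_\infty^\Gamma\rtimes\Gamma$ on the free factors by
$$\theta(g)=\beta_m\,\bar g\,\beta_m^{-1}\qquad(g\in\Delta_{m,i}).$$

The pair $(\theta,\iota)$ identifies $R$ with $H\rtimes\Gamma$, for a $\Gamma$-stable subgroup $H\subset F^\Gamma\times F^\Gamma$. The images of the generators of $R$ can be enumerated, so $H$ is r.e.

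### The varieties

Apply Theorem 4.2 to this $H$, with index set $\Gamma\sqcup\Gamma$. Take $J$ to be the first copy of $\Gamma$. We get a surjection $A\to R$, and $A$ acts on $S^J=S^\Gamma$ through $\theta$.

Choose a minimal point $P\in S^\circ$ with $\mathbb Q(P)=L$. Put
$$p=(\gamma P)_{\gamma\in\Gamma},\qquad p_m=\beta_m\,p,\qquad V_m=V(p_m).$$
This is a computable sequence of smooth projective varieties over $L$.

For $\sigma\in\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$, write $\bar\sigma$ for its image in $\Gamma$, and ${}^\sigma p_m$ for the Galois conjugate of $p_m$. The conjugate of $V_m$ by $\sigma$ is $V({}^\sigma p_m)$. We claim that, for $g\in R$,
$$\theta(g)\cdot{}^\sigma p_m=p_m\iff\theta(g)=\beta_m\,\bar\sigma\,\beta_m^{-1}. \tag{7.1}$$

Write $\theta(g)=h\delta$ with $h\in F^\Gamma$ and $\delta\in\Gamma$. The left side says that $\beta_m^{-1}h\,\delta(\beta_m)$ sends the tuple $(\bar\sigma\delta^{-1}\gamma P)_\gamma$ to $(\gamma P)_\gamma$. All these points are minimal, and the four conjugates of $P$ are distinct. So this holds exactly when $h\,\delta(\beta_m)=\beta_m$ and $\delta=\bar\sigma$. That is the right side.

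By Weil's descent theorem [We], a projective variety has a model over a number field $k$ exactly when it has a continuous descent datum for $\mathrm{Gal}(\overline{\mathbb Q}/k)$. The Galois group acts trivially on $A$, so the cocycle condition here says that the datum is a homomorphism. Theorem 4.2(3) and (7.1) give:

> (†) $V_{m,\overline{\mathbb Q}}$ has a model over $k$ if and only if there is a homomorphism $\mathrm{Gal}(\overline{\mathbb Q}/k)\to A$ with open kernel whose composite with $A\to R\xrightarrow{\theta}F^\Gamma\rtimes\Gamma$ is $\sigma\mapsto\beta_m\bar\sigma\beta_m^{-1}$.

### Existence of models

Suppose that $\Delta_{m,i}$ is one of the free factors of $R$. It maps isomorphically onto $\Delta_i$. By Theorem 4.2(2), the inverse map $\Delta_i\to R=H\rtimes\Gamma$ lifts to a homomorphism $\Delta_i\to A$. By (†), $V_m$ has a model over the fixed field of $\Delta_i$.

So every $V_m$ has models over $L_1$, $L_2$ and $L_3$, and hence over every completion of ℚ. Its field of moduli is contained in $L_1\cap L_2=\mathbb Q$. If $m\in\mathcal M$, the case $i=0$ gives a model over ℚ.

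### Non-existence of models

Suppose $V_m$ has a model over ℚ. By (†), $R$ contains a finite subgroup $K$ that maps onto $\Gamma$ and satisfies
$$\theta(u)=\beta_m\bar u\beta_m^{-1}\qquad\text{for all }u\in K .$$
A finite subgroup of a free product is conjugate into a factor. Since $|K|\geq4$, it follows that $K=g\Delta_{l,0}g^{-1}$ for some $g\in R$ and some $l\in\mathcal M\cup\{0\}$. Multiplying $g$ on the right by an element of $\Delta_{l,0}$, we may assume $\bar g=1$.

Then, for every $\delta\in\Gamma$,
$$\theta(g)\,\beta_l\,\delta\,\beta_l^{-1}\,\theta(g)^{-1}=\beta_m\,\delta\,\beta_m^{-1}.$$
Hence the element
$$\xi=\beta_m^{-1}\,\theta(g)\,\beta_l\in F_\infty^\Gamma$$
commutes with $\Gamma$. Its four coordinates are therefore equal.

Let $\chi:F_\infty^\Gamma\rtimes\Gamma\to\mathbb Z$ be the homomorphism that kills $\Gamma$ and adds the exponent sums of $x_m$ in the four coordinates. Then $\chi(\xi)$ is divisible by $4$.

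On the other hand, $\chi$ vanishes on $\theta(R)$, because $R$ is generated by elements of finite order. If $l\ne m$, this gives $\chi(\xi)=-1$, a contradiction. So $l=m$, and $m\in\mathcal M$. This completes the proof of Theorem A. ∎
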